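\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\at}{\mathtt{a}}
\newcommand{\inv}{^{-1}}
\newcommand{\AB}{\mathcal{AB}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Norm}{Norm}

\title{An atomic Artin presentation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The atomic Matsumoto theorem connects the reduced atomic expressions of a core double coset by atomic braid relations. We remove the reducedness hypothesis and allow inverses. For every Coxeter system of finite rank, the atomic braid relations generate all relations between the lifts of atoms to the Artin group, and these lifts account for all conjugations between standard parabolic subgroups. We also show that the complexified hyperplane complement of every Tits cone intersection is aspherical. This proves a conjecture of Garnier, Heng, Licata and Yacobi.
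\end{abstract}
\maketitle

\section{Introduction}

\subsection{Atoms and their lifts}\label{ss.atoms}

Let $(W,S)$ be a Coxeter system with $S$ finite. Let $A$ be its Artin group, with generators $\sigma_s$ and positive monoid $A^+$, and let $\sigma_w\in A^+$ be the lift of $w\in W$ along a reduced word. A subset $I\subset S$ generates subgroups $W_I$ and $A_I$, and is \emph{finitary} if $W_I$ is finite. In that case $w_I$ is the longest element of $W_I$ and $\Delta_I=\sigma_{w_I}$. We abbreviate $I\sqcup\{s\}$ to $Is$.

\begin{defn}
Suppose that $Is$ is finitary and put $J=w_{Is}Iw_{Is}$. The double coset $\at={}^I_s\at=W_Iw_{Is}W_J$ is an \emph{atom} \cite{EKLP,Ko}. We regard it as an arrow from $I$ to $J$. Its \emph{lift} is $\sigma(\at)=\Delta_I\inv\Delta_{Is}\in A^+$.
\end{defn}

Thus $\sigma(\at)$ lifts the minimal element of $\at$, and $b\mapsto\sigma(\at)\inv b\,\sigma(\at)$ sends the generators of $A_I$ onto those of $A_J$.

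Atoms also start at subsets that are not finitary \cite{BH,GHLY}. Write $I=I^{\mathrm f}\sqcup I^\infty$, where $I^\infty$ is the union of the non-finitary connected components of $I$. Let $S(I)$ consist of the elements of $S\setminus I^\infty$ that commute with all of $I^\infty$. The atoms starting at $I$, their lifts, and the relations below are by definition those for the finitary subset $I^{\mathrm f}$ of $S(I)$, with $I^\infty$ added to every source and target.

\subsection{Atomic braid relations and Matsumoto's theorem}

An \emph{atomic expression} is a composable sequence of atoms, read from left to right. Its \emph{value} is the product of the lifts. A double coset $p=W_IwW_J$ is \emph{core} if $W_Iw=wW_J$. Its \emph{reduced} atomic expressions are those from $I$ whose value is the lift of the minimal element of $p$; see \cite[Section 2]{EKLP}.

If $Ist$ is finitary, exactly two reduced atomic expressions from $I$ have value $\Delta_I\inv\Delta_{Ist}$. One begins with ${}^I_s\at$ and the other with ${}^I_t\at$. The relation equating them is an \emph{atomic braid relation} \cite[Sections 4 and 7]{Ko}.

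\begin{thm}[Ko {\cite[Theorem 5.1]{Ko}}]\label{thm.ko}
Atomic braid relations connect any two reduced atomic expressions of a core coset.
\end{thm}

Ko works with finitary subsets. Garnier, Heng, Licata and Yacobi \cite{GHLY} extended the theorem to all subsets, using the groupoid of Brink and Howlett \cite{BH}.

\subsection{An atomic presentation}

A \emph{signed} atomic expression may also contain formal inverses of atoms. (A formal inverse is not the atom with the opposite direction, whose lift is again positive.) Let $\AB=\AB(W,S)$ be the groupoid whose objects are the subsets of $S$, whose generators are the atoms, and whose defining relations are the atomic braid relations. Taking values gives a functor $\sigma:\AB\to A$.

\begin{thm}\label{thm.main}
Let $I,J\subset S$ be arbitrary.
\begin{enumerate}
\item Two signed atomic expressions starting at $I$ have the same value if and only if they are related by atomic braid relations and by inserting or cancelling inverse pairs. If neither contains an inverse, atomic braid relations suffice.
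\item The map
\begin{equation}\label{eq.main}
\AB(I,J)\longrightarrow\{g\in A\mid g\inv A_Ig=A_J\}/A_J,\qquad \beta\mapsto\sigma(\beta)A_J,
\end{equation}
is a bijection. In particular $\Norm_A(A_I)\cong A_I\rtimes\AB(I,I)$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm.ko} and its extension in \cite{GHLY} are the case of (1) in which both expressions are reduced. The last sentence of (1) follows from classical arguments (Proposition~\ref{prop.pos}); the difficulty lies in the inverses. Surjectivity in (2) is the ribbon property conjectured by Godelle \cite{Go3}.

\begin{ex}
Take type $\widetilde D_4$ with central node $c$ and leaves $1,2,3,4$, and let $I=\{1,2\}$. Three atoms start at $I$, and all end at $I$. Their lifts are $x=\sigma_3$, $y=\sigma_4$ and $z=\sigma_c\sigma_1\sigma_2\sigma_c$. The atomic braid relations are
\[xy=yx,\qquad xzxz=zxzx,\qquad yzyz=zyzy.\]
By Theorem~\ref{thm.main}, these generate all relations between $x,y,z$. So $\Norm_A(A_I)$ is a semidirect product of $\mathbb Z^2$ with the Artin group of type $\widetilde C_2$.
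\end{ex}

\subsection{Tits cone intersections}

Let $\Theta_I$ be the subspace fixed by $W_I$ in the dual of the geometric representation. Its intersection with the Tits cone was studied by Iyama and Wemyss \cite{IW}. Let $\Omega_I$ be the interior of this intersection in $\Theta_I$, and put
\[\M_I=(\Omega_I\times\Omega_I)\setminus\bigcup_H H\times H,\]
where $H$ runs over the reflecting hyperplanes not containing $\Theta_I$. The group $N(W,I)=\Norm_W(W_I)/W_I$ acts freely and properly discontinuously on $\M_I$ \cite{GHLY}. Put $N(A,I)=\Norm_A(A_I)/A_I$.

\begin{thm}\label{thm.kpi}
For every $I\subset S$ the space $\M_I$ is aspherical. There is an isomorphism $\pi_1(\M_I/N(W,I))\cong N(A,I)$ compatible with the maps of both groups to $N(W,I)$.
\end{thm}

This is the conjecture stated in the introduction of \cite{GHLY}, where it is proved for finite $W$.

\subsection{Earlier work and the method}

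Normalizers of parabolic subgroups were described by Paris \cite{Pa1} and Godelle \cite{Go1} for finite $W$, and by Godelle in type FC and in dimension two \cite{Go2,Go3}.

For $I=\emptyset$, Theorem~\ref{thm.main} is trivial and Theorem~\ref{thm.kpi} is the $K(\pi,1)$ conjecture for Artin groups. We claim no priority for that case. A recent OpenAI preprint \cite{OAI} proves the parabolic intersection conjecture, and we recall a companion preprint announcing the $K(\pi,1)$ conjecture by means of ``harmonic heights''. From this recollection comes the idea of measuring a coset by the harmonic extension of the layers of a categorical braid action. We have not consulted either text, so the methods may overlap further. No result from them is used.

We work with the poset of cosets $gA_T$ with $T$ finitary, which underlies the modified Deligne complex of Charney and Davis \cite{CD}. Using Morse theory as in \cite{BB}, we show that the fixed points of $A_I$ in this poset form a contractible subposet when $I$ is finitary. The height is read from the top cohomology of a complex of modules over a preprojective algebra. Top cohomology was used for braid groups of finite type by Brav and Thomas \cite{BT}. Our convex functions are support functions of Harder--Narasimhan polytopes, as in \cite{BKT}, and the passage to a simply laced graph is a standard unfolding \cite{Mu,Cr}.

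\subsection*{Organization of the paper}

Section~\ref{s.artin} collects facts on Artin groups and treats positive expressions. Section~\ref{s.functors} sets up reflection functors. Section~\ref{s.height} defines the height, Section~\ref{s.lower} proves the key connectivity statement, and Section~\ref{s.fixed} deduces contractibility. Theorems~\ref{thm.main} and~\ref{thm.kpi} are proved in Sections~\ref{s.pres} and~\ref{s.tits}.

\part{Preliminaries}

\section{Artin groups}\label{s.artin}

We use the following standard facts. The monoid $A^+$ embeds in $A$ \cite{Pa2}. The subgroup $A_T$ is the Artin group of $(W_T,T)$, and $A_T\cap A_{T'}=A_{T\cap T'}$ \cite{vdL}. In $A^+$, elements with a common multiple have a least one. The generators $\sigma_s$ with $s\in T$ have a common multiple exactly when $T$ is finitary, and then the least one, on either side, is $\Delta_T$. For finitary $T$, any two elements of a coset $gA_T$ have a common lower bound and a common upper bound in the order given by $x\le xb$ for $b\in A_T^+$ \cite{BS,Del}.

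\begin{thm}[Blufstein--Paris \cite{BP}]\label{thm.bp}
If $g\inv A_Ig\subset A_T$, then there are $a\in A_T$ and $K\subset T$ with $(ga)\inv A_I(ga)=A_K$.
\end{thm}

\begin{thm}[\cite{Pa1,Go1,GHLY}]\label{thm.sph}
If $W$ is finite, then \eqref{eq.main} is a bijection.
\end{thm}

Here surjectivity is due to Paris and Godelle. Injectivity is the identification of $\AB$ with the reduced ribbon groupoid in \cite{GHLY}.

The next statement is Matsumoto's argument applied to positive ribbons, and we include it for completeness.

\begin{prop}\label{prop.pos}
Two atomic expressions without inverses that start at $I$ and have the same value are related by atomic braid relations.
\end{prop}

\begin{proof}
Replacing $S$ by $S(I)$, we may assume that $I$ is finitary. Divisibility refers to left divisors. Let $R(I)$ be the set of $b\in A^+$ such that, for each $i\in I$, the element $b\inv\sigma_ib$ is a standard generator and $\sigma_i$ does not divide $b$.

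Let $\at$ be an atom from $I$ to $K$, and let $i\in I$. Then $\sigma_i\sigma(\at)=\sigma(\at)\sigma_k$ for some $k\in K$, and this element is the least common multiple of $\sigma_i$ and $\sigma(\at)$. Hence, for $b\in A^+$, we have $\sigma(\at)b\in R(I)$ if and only if $b\in R(K)$. In particular, values of expressions starting at $I$ lie in $R(I)$.

Suppose that $b\in R(I)$ is divisible by $\sigma_s$ for all $s\in E$. Since $\Delta_Ib\in bA^+$, every generator in $I\sqcup E$ divides $\Delta_Ib$. So $I\sqcup E$ is finitary and $\Delta_I\inv\Delta_{I\sqcup E}$ divides $b$. Taking $|E|=1$ repeatedly shows that every element of $R(I)$ is the value of an expression.

Now induct on the length of the common value $b$. If the first atoms agree, cancel them. Otherwise they are ${}^I_s\at$ and ${}^I_t\at$ with $s\ne t$. Taking $E=\{s,t\}$ gives $b=\Delta_I\inv\Delta_{Ist}b'$, where $b'$ is the value of an expression. Append that expression to both sides of the braid relation for $(I,s,t)$. By induction, each given expression is related to the resulting one with the same first atom.
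\end{proof}

\section{Reflection functors}\label{s.functors}

Fix a subset $J\subset S$ until the end of Section~\ref{s.fixed}. For $s\neq t$ in $S$ put $b_{st}=2\cos(\pi/m_{st})$, which is $2$ if $m_{st}=\infty$.

\subsection{Unfolding}

Let $m$ range over the finite values $m_{st}\ge3$, and put
\[Z=\prod_m\{1,\dots,m-1\},\qquad p(z)=\prod_m\sin(\pi z_m/m)>0\quad(z\in Z).\]
Define a graph $Q$ with vertex set $(S\times Z)\sqcup\{o,o'\}$ and the following edges.
\begin{itemize}
\item If $3\le m_{st}=m<\infty$, one edge joins $(s,z)$ and $(t,z')$ when $z'_m=z_m\pm1$ and all other coordinates agree.
\item If $m_{st}=\infty$, two edges join $(s,z)$ and $(t,z)$.
\item One edge joins $o$ to each $(s,z)$ with $s\notin J$.
\item Two edges join $o'$ to every other vertex.
\end{itemize}
The vertex $o'$ only serves to make $Q$ connected and not of Dynkin type. We say that $(s,z)$ lies \emph{over} $s$. The sum of $p(z')$ over the edges from $(s,z)$ to vertices $(t,z')$ over $t$ equals $b_{st}p(z)$.

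Let $V$ be the real vector space with basis $\alpha_t$, $t\in S\sqcup\{o\}$, ordered coordinatewise. Let $V_T$ be the span of the $\alpha_t$ with $t\in T$. Put $b_{so}=\sum_zp(z)$ for $s\notin J$ and $b_{so}=0$ for $s\in J$. For $s\in S$ and $x\in V$ define
\[e_s(x)=2x_s-\sum_{t\in (S\sqcup\{o\})\setminus\{s\}}b_{st}x_t,\qquad s(x)=x-e_s(x)\alpha_s.\]
On $V_S$ this is the geometric representation of $W$. A dimension vector $d$ for $Q$ with $d_{o'}=0$ has the class
\[[d]=d_o\alpha_o+\sum_{(s,z)}p(z)d_{(s,z)}\alpha_s\in V.\]
In the Coxeter group of $Q$, where a double edge means $\infty$, let $\tilde s$ be the product of the commuting simple reflections over $s$. The identity for $p$ gives $[\tilde sd]=s[d]$. To \emph{unfold} a word in $S$ is to replace each letter $s$ by the letters of $\tilde s$.

\begin{lem}\label{lem.unfold}
Reduced words unfold to reduced words. The two sides of a braid relation of $W$ unfold to words for the same element.
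\end{lem}

\begin{proof}
Let $s_1\cdots s_r$ be reduced, and apply $\tilde s_1\cdots\tilde s_{i-1}$ to a simple root over $s_i$. The result is a root whose class is a positive multiple of $s_1\cdots s_{i-1}(\alpha_{s_i})$, so it is a positive root. This proves the first claim.

If $m=m_{st}<\infty$, the subgraph over $\{s,t\}$ is a disjoint union of $2|Z|/(m-1)$ diagrams of type $A_{m-1}$. Its longest element has length $m|Z|$. Both sides of the relation unfold to reduced words of this length.
\end{proof}

\subsection{Preprojective algebras}

Let $\Pi$ be the completed preprojective algebra of $Q$ over $\mathbb C$, with vertex idempotents $\varepsilon_v$. Put $\q_v=\Pi(1-\varepsilon_v)\Pi$. This ideal is idempotent, and $\Pi/\q_v$ is the simple module $S_v$. We use the following facts from \cite[Section III.1]{BIRS}; see also \cite{IR,BKT}.
\begin{itemize}
\item There is an exact sequence $0\to\varepsilon_v\Pi\to\bigoplus\varepsilon_u\Pi\to\varepsilon_v\q_v\to0$, with one summand for each edge joining $v$ to a vertex $u$.
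\item For a reduced word $v_1\cdots v_r$ in the Coxeter group of $Q$, the ideal $\q_{v_1}\cdots\q_{v_r}$ depends only on the group element and equals $\q_{v_1}\otimes^{\mathbf L}_\Pi\cdots\otimes^{\mathbf L}_\Pi\q_{v_r}$. On either side it is a tilting module of projective dimension at most one, with endomorphism ring $\Pi$.
\end{itemize}

Let $\D$ be the full subcategory of the derived category of $\Pi$ on the complexes with finite-dimensional total cohomology in which $S_{o'}$ does not occur. We use its standard $t$-structure, and \emph{module} means an object of the heart. A \emph{$T$-module} is a module whose composition factors all lie over $T$. We write $[Y]\in V$ for the alternating sum of the classes of the dimension vectors of the $H^j(Y)$.

Let $F_s$ be the composite of the commuting functors $\q_v\otimes^{\mathbf L}_\Pi-$ for $v$ over $s$. By Lemma~\ref{lem.unfold} and the facts above, the $F_s$ are autoequivalences of $\D$ that satisfy the braid relations of $A$ up to isomorphism. For a reduced word $w=s_1\cdots s_r$ put $F_w=F_{s_r}\cdots F_{s_1}$. The same facts give:
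\begin{enumerate}
\item[(F1)] $F_s^{\pm1}$ preserves the multiplicity of $S_u$ in each $H^j$ unless $u$ lies over $s$. Also $F_sS_o\cong S_o$ for $s\in J$.
\item[(F2)] $[F_wY]=w\inv[Y]$.
\item[(F3)] For a module $N$, the cohomology of $F_wN$ lies in degrees $-1,0$, and that of $F_w\inv N$ in degrees $0,1$.
\end{enumerate}
For $b=\sigma_{s_1}\cdots\sigma_{s_r}\in A^+$, let $E_b=H^0F_{s_r}\cdots F_{s_1}$, a right exact functor on modules. If $Y\in\D^{\le k}$, then $F_{s_r}\cdots F_{s_1}Y$ lies in $\D^{\le k}$ and has $E_bH^k(Y)$ as its $k$-th cohomology. We write $E_w$ for $E_{\sigma_w}$.

\begin{lem}\label{lem.modules}
Let $N$ be a module, $s\in S$, $T\subset S$ and $w\in W_T$.
\begin{enumerate}
\item $E_sN$ has no simple quotient over $s$, and $E_sE_sN$ surjects onto $E_sN$.
\item If $T$ is finitary, then $E_{w_T}$ kills every $T$-module.
\item If $N$ has no simple quotient over $T$, then $H^1(F_w\inv N)=0$.
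\item We have $[E_wN]\ge w\inv[N/X]$ for every $T$-submodule $X\subset N$, with equality for some $X$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $E_s=\q\otimes_\Pi-$, where $\q$ is the product of the commuting idempotent ideals $\q_v$ with $v$ over $s$. So $\q_v\q=\q$ for these $v$, and multiplication $\q\otimes_\Pi\q\to\q$ is onto.

(2) For $v$ over $s\in T$ we have $\q_v\otimes_\Pi S_v=\q_v/\q_v^2=0$, so $E_sS_v=0$. Some reduced word for $w_T$ begins with $s$, so $E_{w_T}S_v=0$. Now use right exactness.

(3) By (F1), $B=H^1(F_w\inv N)$ is a $T$-module. If $B\ne0$, there is a nonzero map $F_w\inv N\to B[-1]$, hence a nonzero map $N\to F_wB[-1]$. The target lies in $\D^{\ge0}$ and its $H^0$ is a $T$-module. So $N$ has a simple quotient over $T$.

(4) Right exactness, (F3) and (F2) give
\[[E_wN]\ge[E_w(N/X)]\ge[F_w(N/X)]=w\inv[N/X].\]
The modules killed by $E_w$ are closed under quotients and extensions, and they are $T$-modules by (F1). Let $X$ be the largest such submodule of $N$. Then $E_wN=E_w(N/X)$, and it remains to show that $B=H^{-1}F_w(N/X)$ vanishes.

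If not, the nonzero map $B[1]\to F_w(N/X)$ gives a nonzero map from $Y=F_w\inv B[1]\in\D^{\le0}$ to $N/X$. It factors through $H^0(Y)$, and $E_wH^0(Y)=H^0(B[1])=0$. Its image is therefore a nonzero submodule of $N/X$ killed by $E_w$, contradicting the choice of $X$.
\end{proof}

\part{The poset of cosets}

\section{Heights}\label{s.height}

Let $\X$ be the set of cosets $c=gA_T$ with $T$ finitary, ordered by inclusion. We call $T$ the \emph{type} of $c$. Topological terms applied to a poset refer to its order complex. Note that $\X$ is connected.

For $g\in A$ define $M_g\in\D$, up to isomorphism, by
\[M_1=S_o,\qquad M_{g\sigma_s^{\pm1}}=F_s^{\pm1}M_g,\]
and put $f^j(g)=[H^j(M_g)]\ge0$. By (F1), the coordinate $f^j_t$ is constant on $gA_T$ when $t\notin T$. The coordinate $f^j_o$ is $1$ for $j=0$ and is $0$ otherwise. Moreover $M_{ag}\cong M_g$ for $a\in A_J$.

The symmetric matrix $C_T=(e_s(\alpha_t))_{s,t\in T}$ is positive definite exactly when $T$ is finitary. In that case $C_T\inv$ has nonnegative entries and positive diagonal.

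\begin{defn}
Let $c=gA_T\in\X$. Let $h^j(c)\in V$ be the unique vector that agrees with $f^j(g)$ outside $T$ and satisfies $e_s(h^j(c))=0$ for $s\in T$. Let $\deg c\ge0$ be the largest $j$ with $h^j(c)\ne0$. Put $h(c)=h^{\deg c}(c)$ and $e_s(c)=e_s(h(c))$. The \emph{height} of $c$ is
\[\hgt(c)=(\deg c,\ |h(c)|),\qquad\text{where }|x|=\sum_{s\in S}x_s.\]
Heights are ordered lexicographically.
\end{defn}

We have $h^j(c)\ge0$. Each $|h(c)|$ is a nonnegative integer combination of a fixed finite set of positive reals, so the heights form a well-ordered set. The vectors $h^j(c)$ are invariant under the left action of $A_J$ on $\X$. If $c\subset c'$, then $\deg c\ge\deg c'$.

\begin{lem}\label{lem.compare}
Let $c\subset c'$ have types $T\subsetneq T'$. There are $\gamma_s,\gamma'_s>0$ with the following properties.
\begin{enumerate}
\item $\hgt(c)$ is greater than, equal to, or less than $\hgt(c')$ according to the sign of $\sum_{s\in T'\setminus T}\gamma_se_s(c)$.
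\item If $\deg c=\deg c'$, then $|h(c)|-|h(c')|=\sum_{s\in T'\setminus T}\gamma'_s(h_s(c)-h_s(c'))$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $k=\deg c$ and $x=h^k(c)-h^k(c')\in V_{T'}$. For $s\in T'$ we have $e_s(x)=e_s(c)$, which vanishes if $s\in T$. Applying $C_{T'}\inv$ expresses $|x|$ as the sum in (1). This proves (1) if $\deg c'=k$. If $\deg c'<k$, then $k>0$ and $|x|=|h^k(c)|>0$, so (1) holds again. For (2), apply $C_T\inv$ to express the coordinates of $x$ in $T$ as nonnegative combinations of those in $T'\setminus T$.
\end{proof}

\begin{lem}\label{lem.pf}
Let $K\subset S$ be connected and not finitary. Let $x\ge0$ satisfy $e_s(x)\ge0$ for all $s\in K$. Then $e_s(x)=0$ and $b_{st}x_t=0$ for all $s\in K$ and $t\in(S\sqcup\{o\})\setminus K$.
\end{lem}

\begin{proof}
By Perron--Frobenius, the smallest eigenvalue $\lambda\le0$ of $C_K$ has an eigenvector $y$ with positive entries. Thus
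\[0\ge\lambda\sum_{s\in K}y_sx_s=\sum_{s\in K}y_s\Big(e_s(x)+\sum_{t\notin K}b_{st}x_t\Big),\]
and every term on the right is nonnegative.
\end{proof}

For $c\in\X$ of type $T$ and $T\subset R\subset S$, define
\begin{align*}
U_R(c)&=\{c'\in\X\mid c'\supsetneq c,\ \hgt(c')<\hgt(c),\ \text{the type of $c'$ lies in $R$}\},\\
L(c)&=\{c'\in\X\mid c'\subsetneq c,\ \hgt(c')\le\hgt(c)\}.
\end{align*}

\begin{lem}\label{lem.up}
If $e_s(c)>0$ for some $s\in R$, then $U_R(c)$ is contractible. Otherwise it is empty.
\end{lem}

\begin{proof}
Let $E=\{s\in R\mid e_s(c)>0\}$. By Lemma~\ref{lem.pf}, every component of $T\sqcup E$ that meets $E$ is finitary. So $T\sqcup E$ is finitary. Identify the cosets above $c$ with their types. By Lemma~\ref{lem.compare}(1), each $T'\in U_R(c)$ meets $E$, and $T\sqcup E'\in U_R(c)$ whenever $\emptyset\ne E'\subset E$. If $E\neq\emptyset$, the order-preserving maps $T'\supset T\sqcup(T'\cap E)\subset T\sqcup E$ contract $U_R(c)$.
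\end{proof}

\section{Lower links}\label{s.lower}

Call $c\in\X$ \emph{unstable} if it contains a coset of smaller height, and \emph{semistable} otherwise. This section shows that $L(c)$ is connected when $c$ is unstable.

Put $D_k=\{g\in A\mid M_g\in\D^{\le k}\}$. Then $D_kA^+\subset D_k$.

\begin{lem}\label{lem.domain}
Let $c\in\X$ have type $T$ and degree $k$.
\begin{enumerate}
\item The set $c\cap D_k$ is nonempty.
\item Any $g,g'\in c\cap D_k$ lie in $g_0A_T^+$ for some $g_0\in c\cap D_k$.
\item If $g\in D_k$, $s\in S$ and $b\in A^+$, then $f^k(g\sigma_s^2b)\ge f^k(g\sigma_sb)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $g\in c\cap D_j$ with $j>k$, then $H^j(M_g)$ is a $T$-module. So $g\Delta_T\in D_{j-1}$ by Lemma~\ref{lem.modules}(2).

(2) Choose a common lower bound $m\in c$ of $g$ and $g'$. On the set $\Sigma=mA_T^+\cap D_k$ consider the steps $x\to x\sigma_s\inv$ with $s\in T$ that stay in $\Sigma$. Every sequence of steps terminates.

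Suppose that steps $s\ne t$ are both possible at $x$. By Lemma~\ref{lem.modules}(1), $H^k(M_x)$ has no simple quotient over $\{s,t\}$. By Lemma~\ref{lem.modules}(3) and (F3), the element $x'=x\Delta_{\{s,t\}}\inv$ lies in $D_k$. It lies in $mA_T^+$ because $\sigma_s$ and $\sigma_t$ are right divisors of $m\inv x$. As $\Sigma A_T^+\subset\Sigma$, both $x\sigma_s\inv$ and $x\sigma_t\inv$ lead to $x'$ by steps.

Newman's diamond lemma now shows that the steps are confluent. A common upper bound of $g$ and $g'$ leads to both of them, so they lead to a common element $g_0$.

(3) Apply the right exact functor $E_b$ to the surjection in Lemma~\ref{lem.modules}(1), with $N=H^k(M_g)$.
\end{proof}

Fix $c$ of type $T$ and degree $k$. A \emph{vertex} of \emph{colour} $v\in T$ is a coset $y\subset c$ of type $T\setminus v$ and degree $k$. Put $\delta(y)=h_v(y)-h_v(c)$. All elements of $L(c)$ have degree $k$, and Lemma~\ref{lem.compare}(2) gives the following.
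\begin{itemize}
\item A vertex $y$ lies in $L(c)$ if and only if $\delta(y)\le0$.
\item Every element of $L(c)$ is contained in a vertex that lies in $L(c)$.
\item A nonempty intersection of vertices in $L(c)$ lies in $L(c)$.
\item If $c$ is unstable, then $\delta(z)<0$ for some vertex $z$.
\end{itemize}

Let $\omega_v\in V_T^*$, for $v\in T$, be the basis dual to the $\alpha_v$. The cones spanned by the $w\omega_v$, for fixed $w\in W_T$, are the Weyl chambers of $V_T^*$. For $g\in c\cap D_k$, the \emph{apartment} of $g$ consists of the vertices $g\sigma_wA_{T\setminus v}$ with $w\in W_T$. Such a vertex depends only on the ray through $w\omega_v$. With $N=H^k(M_g)$, define
\begin{equation}\label{eq.psi}
\Psi_g(\xi)=\max_X\ \xi\big([N/X]-h(c)\big)\qquad(\xi\in V_T^*),
\end{equation}
where $X$ runs over the $T$-submodules of $N$. This function is convex and positively homogeneous. Put $K_g=\{\xi\mid\Psi_g(\xi)\le0\}$.

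\begin{lem}\label{lem.apt}
The function $\Psi_g$ is linear on each Weyl chamber, and $\Psi_g(w\omega_v)=\delta(g\sigma_wA_{T\setminus v})$. If $K_g$ is not a line, then the vertices of the apartment with $\delta\le0$ lie in one component of $L(c)$.
\end{lem}

\begin{proof}
The vector $h(c)$ is fixed by $W_T$, and $f^k(g\sigma_w)=[E_wN]$. So Lemma~\ref{lem.modules}(4) gives
\[\Psi_g(w\theta)=\theta\big(f^k(g\sigma_w)-h(c)\big)\]
for every nonnegative combination $\theta$ of the $\omega_v$. This is the first claim.

Let $\xi\in K_g\setminus\{0\}$, and take the smallest face of a Weyl chamber that contains $\xi$. By linearity, $\Psi_g\le0$ on at least one ray of this face. The vertices given by such rays have a common element, so they lie in one component of $L(c)$. This component is a locally constant function of $\xi$, since points near $\xi$ lie in faces containing its face. Finally, a convex cone with its origin removed is connected unless it is a line.
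\end{proof}

Call $v\in T$ \emph{isolated} if it commutes with all of $T$.

\begin{lem}\label{lem.shorten}
Let $g_0\in c\cap D_k$ and $b\in A_T^+$. Suppose that $v\in T$ is not isolated and that $y=g_0bA_{T\setminus v}$ has $\delta(y)\le0$. Then $y$ is connected in $L(c)$ to a vertex $y_0$ of the apartment of $g_0$ with $\delta(y_0)\le\delta(y)$.
\end{lem}

\begin{proof}
We induct on the length of $b$. If $b$ lifts an element of $W_T$, take $y_0=y$. Otherwise the shortest non-reduced suffix of a word for $b$ gives $b=b_1\sigma_s^2\sigma_w$, with $b_1\in A_T^+$ and $sw>w$. Put
\[g=g_0b_1\sigma_s,\qquad y'=g\sigma_wA_{T\setminus v}.\]
Lemma~\ref{lem.domain}(3) gives $\delta(y')\le\delta(y)$, and the induction hypothesis applies to $y'$. So it suffices to connect $y$ to $y'$. They lie in the apartment of $g$, on the rays through $sw\omega_v$ and $w\omega_v$. By Lemma~\ref{lem.apt} we are done unless these rays differ and $K_g$ is a line. We show that this cannot happen.

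In that case $s$ negates $w\omega_v$, so $w\omega_v$ is proportional to $e_s\in V_T^*$ and $K_g=\R e_s$. Since $\Psi_g(e_s)$ and $\Psi_g(-e_s)$ are both at most $0$, formula \eqref{eq.psi} shows that $e_s([X])=0$ for every $T$-submodule $X$ of $H^k(M_g)$. Apply this to the terms of a composition series of $X$. As $e_s(\alpha_s)\neq0$, no composition factor of $X$ lies over $s$. Thus $\omega_s([X])=0$ for all $X$, and \eqref{eq.psi} gives $\Psi_g(\omega_s)+\Psi_g(-\omega_s)=0$.

Hence $\omega_s$ lies on the line $K_g=\R e_s$, which means that $s$ is isolated. Then $w\inv\alpha_s=\pm\alpha_s$, so $0\ne(w\omega_v)(\alpha_s)=\pm\omega_v(\alpha_s)$. It follows that $v=s$ is isolated, a contradiction.
\end{proof}

\begin{prop}\label{prop.conn}
If $c$ is unstable, then $L(c)$ is connected.
\end{prop}

\begin{proof}
Let $z$ be a vertex with $\delta(z)<0$, of colour $u$. It suffices to connect every vertex $y\in L(c)$ to $z$. Let $v$ be the colour of $y$. If $u$ and $v$ lie in different components of $T$, then $A_T=A_{T\setminus u}A_{T\setminus v}$. So $y\cap z\neq\emptyset$ and we are done.

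Assume that they lie in the same component. By Lemma~\ref{lem.domain}(1) for $y$ and $z$, and Lemma~\ref{lem.domain}(2) for $c$, there is $g_0\in c\cap D_k$ such that $y$ and $z$ both meet $g_0A_T^+$.

Suppose that the component has at least two elements. By Lemma~\ref{lem.shorten} we may assume that $y$ and $z$ lie in the apartment of $g_0$. As $\Psi_{g_0}$ takes a negative value, $K_{g_0}$ has nonempty interior and is not a line. Now Lemma~\ref{lem.apt} applies.

Otherwise $u=v$ is isolated, and $y,z$ are among the vertices $y_i=g_0\sigma_v^iA_{T\setminus v}$ with $i\ge0$. For $i<j$ and $g=g_0\sigma_v^i$, Lemma~\ref{lem.domain}(3) and convexity give
\[\delta(y_i)+\delta(y_j)\ge\delta(y_i)+\delta(y_{i+1})=\Psi_g(\omega_v)+\Psi_g(-\omega_v)\ge0.\]
Since $\delta(y)+\delta(z)<0$, we have $y=z$.
\end{proof}

\section{Fixed points}\label{s.fixed}

Let $c\in\X$ have type contained in $R$. Call $c$ \emph{$R$-minimal} if it is semistable and $e_s(c)\le0$ for all $s\in R$. By Lemma~\ref{lem.up}, this says that no coset comparable to $c$ and of type contained in $R$ has smaller height.

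\begin{lem}\label{lem.tie}
If $c\subset c'$ have the same height and $c'$ is $R$-minimal, then $h(c)=h(c')$ and $c$ is $R$-minimal.
\end{lem}

\begin{proof}
Let $T\subset T'$ be the types. If $e_s(c)>0$ for some $s\in T'$, then $cA_{Ts}\subset c'$ has smaller height than $c'$, which is impossible. So $e_s(c)\le0$ for $s\in T'$, and Lemma~\ref{lem.compare}(1) forces $e_s(c)=0$ for $s\in T'$. Hence $h(c)=h(c')$. Since every subcoset of $c$ lies in $c'$, the coset $c$ is semistable.
\end{proof}

In the next lemma either $P=\X$ and $R=S$, or $P=L(c_0)$ and $R$ is the type of $c_0$. In both cases $L(c)$ and $U_R(c)$ lie in $P$ whenever $c\in P$. Let $P_{\min}$ be the set of $R$-minimal elements of $P$. It contains all elements of least height, and the height is constant on each of its components.

\begin{lem}\label{lem.morse}
Let $G\subset A_J$ be a subgroup preserving $P$. Suppose that $L(c)^G$ is contractible for every unstable $c\in P^G$. Then the inclusion $P_{\min}^G\subset P^G$ is a homotopy equivalence.
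\end{lem}

\begin{proof}
Start with $P_{\min}^G$ and add the other elements $c\in P^G$ in order of increasing height, breaking ties by increasing size of the type. This order has well-ordered values, and elements with the same value are incomparable.

An element of $P_{\min}$ that is comparable to $c$ has height at most $\hgt(c)$. If it contains $c$, the inequality is strict by Lemma~\ref{lem.tie}. So when $c$ is added, its link among the elements already present is the join of $L(c)^G$ and $U_R(c)$. Here we use that a coset containing a $G$-fixed coset is $G$-fixed.

Since $c$ is not $R$-minimal, one factor of the join is contractible, by Lemma~\ref{lem.up} or by hypothesis. Attaching cones along contractible subcomplexes preserves the homotopy type, and the claim follows by transfinite induction.
\end{proof}

\begin{prop}\label{prop.down}
If $c\in\X$ is unstable and fixed by a subgroup $G\subset A_J$, then $L(c)^G$ is contractible.
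\end{prop}

\begin{proof}
We induct on the size of the type $T$ of $c$, for all $G$ at once. Put $P=L(c)$. By induction, Lemma~\ref{lem.morse} applies to $P$, both for $G$ and for the trivial group. By Proposition~\ref{prop.conn}, $P_{\min}$ is connected. So it is the set of elements of least height in $P$, and this height is less than $\hgt(c)$.

For $c'\in P_{\min}$ put $m(c')=c'A_{T'}$, where $T'=\{s\in T\mid e_s(c')=0\}$. This coset has the same height as $c'$, so it differs from $c$ and lies in $P_{\min}$. By Lemma~\ref{lem.tie}, the map $m$ takes the same value on comparable elements. It is therefore constant, and its value is the greatest element of $P_{\min}$. That element is fixed by $G$. Hence $P_{\min}^G$ is contractible, and so is $P^G$.
\end{proof}

\begin{thm}\label{thm.fixed}
Every $S$-minimal coset is contained in $A_J$. If $J$ is finitary, then $\X^{A_J}$ is contractible.
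\end{thm}

\begin{proof}
By Proposition~\ref{prop.down}, Lemma~\ref{lem.morse} applies to $\X$. Taking $G$ trivial shows that $\X_{\min}$ is connected. It contains the coset $\{1\}$, which has the least possible height $(0,0)$. So $\X_{\min}$ consists exactly of the cosets of degree $0$ with $h(c)=\alpha_o$.

If $s$ lies in the type of such a coset, then $0=e_s(\alpha_o)=-b_{so}$, so $s\in J$. Following a path from $\{1\}$ in $\X_{\min}$ now shows that all its elements are contained in $A_J$.

If $J$ is finitary, then $A_J\in\X_{\min}$, and it is the only element of $\X_{\min}$ fixed by $A_J$. Apply Lemma~\ref{lem.morse} with $G=A_J$.
\end{proof}

\part{Atomic relations}

\section{The atomic presentation}\label{s.pres}

\subsection{Finitary subsets}

Let $I$ be finitary. Write $\AB_T=\AB(W_T,T)$; it has an obvious functor to $\AB$ on the finitary subsets of $T$. For finitary $T$ this functor is faithful, by Theorem~\ref{thm.sph}.

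Consider the pairs $(\beta,T)$, where $\beta\in\AB(I,K)$ for some $K$, and $T\supset K$ is finitary. Identify $(\beta,T)$ with $(\beta\gamma,T)$ for every $\gamma$ in $\AB_T$ starting at $K$. The classes $[\beta,T]$ form a poset $\Y_I$, with $[\beta,T]\le[\beta,T']$ for $T\subset T'$. This poset is connected, because $[\beta,Ks]=[\beta\,{}^K_s\at,Ks]$.

\begin{prop}\label{prop.cover}
The map $\pi:\Y_I\to\X^{A_I}$ given by $[\beta,T]\mapsto\sigma(\beta)A_T$ is an isomorphism of posets. In particular $\Y_I$ is contractible.
\end{prop}

\begin{proof}
The map is well defined since $\sigma(\beta)\inv A_I\sigma(\beta)=A_K\subset A_T$. The elements above $[\beta,T]$ and those above its image are both indexed by the finitary sets containing $T$. We show that $\pi$ is also a bijection on the elements below $[\beta,T]$. These are the $[\beta\gamma,T']$ with $\gamma\in\AB_T(K,K')$ and $K'\subset T'\subset T$.

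Let $c\subset\sigma(\beta)A_T$ be an $A_I$-fixed coset of type $T'$. Theorem~\ref{thm.bp} gives $g\in c$ and $K'\subset T'$ with $g\inv A_Ig=A_{K'}$. Then $\sigma(\beta)\inv g\in A_T$ conjugates $A_K$ onto $A_{K'}$. By Theorem~\ref{thm.sph} it lies in $\sigma(\gamma)A_{K'}$ for some $\gamma\in\AB_T(K,K')$. So $c=\pi[\beta\gamma,T']$.

Suppose that $[\beta\gamma,T']$ and $[\beta\gamma',T']$ have the same image, so that $\sigma(\gamma\inv\gamma')\in A_{T'}$. Surjectivity in Theorem~\ref{thm.sph} for $T'$ gives a morphism of $\AB_{T'}$ with the same image as $\gamma\inv\gamma'$ under \eqref{eq.main}. By injectivity for $T$, it equals $\gamma\inv\gamma'$ in $\AB_T$. So the two classes coincide.

In both posets, an element has at most one element of each type above it. The bijections just found are therefore isomorphisms of posets, and $\pi$ is an isomorphism on the star of every element. Thus $\pi$ is a covering of order complexes. Its source is connected, and its target is contractible by Theorem~\ref{thm.fixed} with $J=I$. So $\pi$ is an isomorphism.
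\end{proof}

\subsection{Proof of Theorem~\ref{thm.main}}

Part (1) follows from part (2) and Proposition~\ref{prop.pos}, since the source and value of an expression determine its target. We prove part (2), and may assume that the right side of \eqref{eq.main} is nonempty.

Suppose first that $I$ is finitary. Then $W_J$ is conjugate to $W_I$, so $J$ is finitary and $|J|=|I|$. The elements $[\beta,J]$ of $\Y_I$ are just the morphisms $\beta\in\AB(I,J)$, because no atom of $\AB_J$ starts or ends at $J$. Every coset on the right side of \eqref{eq.main} lies in $\X^{A_I}$. So Proposition~\ref{prop.cover} shows that \eqref{eq.main} is bijective.

For general $I$ we use the following lemma.

\begin{lem}\label{lem.infinite}
If $g\inv A_Ig=A_J$, then $I^\infty\subset J$ and $g\in A_{S(I)}A_J$.
\end{lem}

\begin{proof}
Use the objects and heights attached to $J$, and put $Y=M_{g\inv}$. For $s\in I^\infty$ we have $g\inv\sigma_s\in A_Jg\inv$, so $F_sY\cong Y$. By (F3), $E_sH^j(Y)$ embeds in $H^j(F_sY)$. Hence $x=f^j(g\inv)$ satisfies $x\ge s(x)$ by Lemma~\ref{lem.modules}(4), that is, $e_s(x)\ge0$.

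Apply Lemma~\ref{lem.pf} to each component of $I^\infty$. For every $j$ it gives $e_s(x)=0$ for $s\in I^\infty$, and $x_t=0$ for all $t\notin I^\infty$ with $b_{st}>0$ for some $s\in I^\infty$. Since $f^0_o=1$, we get $b_{so}=0$ for $s\in I^\infty$. So $I^\infty\subset J$.

Let $c\in\X$ have least height among the cosets contained in $g\inv A_{S(I)}$. Then $c$ is $S(I)$-minimal, and $h(c)$ agrees with $f^{\deg c}(g\inv)$ outside $S(I)$. For $s\in I^\infty$ this gives $e_s(c)=0$. Every other $t\in S\setminus S(I)$ is adjacent to $I^\infty$, so $h_t(c)=0$ and $e_t(c)\le0$. Thus $c$ is $S$-minimal, and $c\subset A_J$ by Theorem~\ref{thm.fixed}. Therefore $g\inv A_{S(I)}$ meets $A_J$.
\end{proof}

Let $g\inv A_Ig=A_J$. Applying the lemma to $g$ and to $g\inv$ gives $I^\infty=J^\infty$. It also shows that $gA_J$ contains some $a\in A_{S(I)}$. Intersecting $a\inv A_Ia=A_J$ with $A_{S(I)}$ gives $a\inv A_{I^{\mathrm f}}a=A_{J^{\mathrm f}}$, and $a$ is unique modulo $A_J\cap A_{S(I)}=A_{J^{\mathrm f}}$. So the right side of \eqref{eq.main} is unchanged when $S,I,J$ are replaced by $S(I),I^{\mathrm f},J^{\mathrm f}$. The left side is unchanged by definition. The finitary case completes the proof. \qed

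\section{Tits cone intersections}\label{s.tits}

Let $C_T^\circ$ be the open face of type $T$ of the fundamental chamber of the Tits cone. We recall the following from \cite{IW} and \cite[Sections 3 and 4]{GHLY}. The arrangement in $\Omega_I$ is locally finite. Its chambers are the cells $wC_K^\circ\subset\Theta_I$ with $|K|=|I|$. The group $N(W,I)$ permutes them freely, with one orbit for each $K$ connected to $I$ by atoms. The wall crossings out of $wC_K^\circ$ correspond to the atoms starting at $K$. The two minimal galleries from a chamber to its opposite around a face of codimension two are the sides of an atomic braid relation.

\begin{lem}\label{lem.faces}
A face $wC_T^\circ$ of a chamber $wC_K^\circ$ lies in $\Omega_I$ if and only if $T=K^\infty\sqcup T'$ with $T'\subset S(K)$ finitary.
\end{lem}

\begin{proof}
Translating by $w\inv$, we may assume that $w=1$ and $K=I$. Let $x\in C_T^\circ$ and $\theta\in C_K^\circ$. If $x\in\Omega_I$, then $x-\epsilon\theta$ lies in the Tits cone for small $\epsilon>0$. It is negative on all positive roots of $W_T$ that are not roots of $W_K$, so there are finitely many such roots. By \cite[Proposition 4.2]{Deo}, each component of $T$ not contained in $K$ is then finitary. This is the stated condition.

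Conversely, suppose that the condition holds. Any point of $\Theta_K$ near $x$ is moved into the closed fundamental chamber by an element of the finite group $W_{T'}$. So $x$ is an interior point.
\end{proof}

By Salvetti's theorem \cite{Sal}, in the form \cite[Theorem 3.1]{Pa3} for locally finite arrangements in open convex cones, $\M_I$ is homotopy equivalent to the Salvetti complex. This regular cell complex has a cell of dimension $d$ for each chamber together with a face of codimension $d$ in $\Omega_I$. Its oriented edges are the wall crossings, and its $2$-cells impose the relations around faces of codimension two.

\begin{proof}[Proof of Theorem~\ref{thm.kpi}]
In $\M_I$, a vertex $C$ of the Salvetti complex corresponds to the contractible subspace $C\times\Omega_I$. An edge out of $C$ corresponds to a path whose first coordinate crosses a wall while its second stays in $C$. This description is $N(W,I)$-equivariant. Passing to the quotient gives $\pi_1(\M_I/N(W,I))\cong\AB(I,I)$, and the deck transformation of $\beta$ is the image of $\sigma(\beta)$ in $N(W,I)$. Theorem~\ref{thm.main}(2) now gives the second assertion.

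By Lemma~\ref{lem.faces}, the universal cover of the Salvetti complex has a cell $(\beta,T)$ for each morphism $\beta\in\AB(I,K)$ and each finitary $T$ with $K^{\mathrm f}\subset T\subset S(I)$. The faces of this cell have the form $(\beta\gamma,T')$ with $\gamma$ in $\AB_T$ and $T'\subset T$. So $(\beta,T)\mapsto[\beta,T]$ is an order-preserving map from the poset of cells to the poset $\Y_{I^{\mathrm f}}$ formed in $S(I)$.

The cells that map below or to $[\beta,T]$ are all the $(\beta\gamma,T')$ with $\gamma$ in $\AB_T$ and $T'\subset T$. Since $\AB_T\to\AB$ is faithful, they form the universal cover of the Salvetti complex of the reflection arrangement of $W_T$ restricted to the fixed space of $W_{K^{\mathrm f}}$. Modulo its centre, this is a finite simplicial arrangement. By Deligne's theorem \cite{Del}, that universal cover is contractible.

Quillen's fibre lemma \cite[Proposition 1.6]{Qui} therefore shows that the universal cover of $\M_I$ is homotopy equivalent to $\Y_{I^{\mathrm f}}$. The latter is contractible by Proposition~\ref{prop.cover}.
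\end{proof}

\end{document}
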